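# The isomorphism problem for Artin groups: twists do not suffice, and a solution in the locally reducible case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isomorphic Artin groups whose Coxeter groups are not isomorphic. This disproves the conjecture that isomorphic Artin groups have twist-equivalent defining graphs. We then solve the isomorphism problem for locally reducible Artin groups, using moves that include the new isomorphisms. In particular, two-dimensional Artin groups determine their graphs up to twists, and even Artin groups determine their graphs up to isomorphism.

## 1. Introduction

A *labelled graph* Γ is a finite simplicial graph with an integer $m_{st}\ge2$ on each edge. The Artin group $A_\Gamma$ is generated by the vertices, with a relation $sts\cdots=tst\cdots$ of length $m_{st}$ for each edge. Adding the relations $s^2=1$ gives the Coxeter group $W_\Gamma$. The *twists* of [BMMN], recalled in §3, change the graph but neither group. Charney asked the following questions ([C2, Problem 28]; see [V, §1.1]).

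1. Which graphs define isomorphic Artin groups?
2. Must such graphs be twist equivalent?
3. Must their Coxeter groups be isomorphic?

A positive answer to Question 2 has been conjectured; see [S].

**Previous results.** The answers to Questions 2 and 3 are positive for right-angled groups [Ba, Dr], among groups of spherical or affine type [P, HNRSV], and for groups of large type [V, MV].

For two-dimensional groups, Vaskou [V] classified the dihedral Artin subgroups, proved that the number of edges with a given label $m\ge3$ is an invariant, and answered Question 3 under further hypotheses. Even Artin groups are conjectured to determine their graphs, which is known under restrictions on the labels [BGP]; see also [ELM].

For arbitrary Artin groups, the existence of a separating vertex [JMS1] and the girth [S] are invariants. Sartori [S] also distinguishes the groups defined by cycles, and asks whether the numbers of vertices and edges are invariants.

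**New results.** Questions 2 and 3 have negative answers.

**Theorem A.** *For every $q\ge2$ there are $q$ connected graphs, with $6q$ vertices and labels 2 and 3, whose Artin groups are isomorphic and whose Coxeter groups are pairwise non-isomorphic. In particular, no two of these graphs are twist equivalent.*

These isomorphisms do not preserve the set of conjugates of generators. They therefore do not contradict the reflection-preserving conjecture [BMMN, Conjecture 8.2] studied in [JMS2].

A graph is *locally reducible* [C1] if it has no triangle labelled $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. This class contains all graphs without the label 3, hence all *even* graphs, whose labels are all even. It also contains all *two-dimensional* graphs, in which no triangle generates a finite Coxeter group. We answer Question 1 for this class.

**Theorem B.** *Let Γ be locally reducible and let Λ be any labelled graph.*

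1. *$A_\Gamma\cong A_\Lambda$ if and only if Γ and Λ are related by the moves (M0)–(M3) of §3. This is decidable. It implies that Λ is locally reducible, and that Γ and Λ have the same number of vertices and the same number of edges with each label.*
2. *Suppose that Γ is two-dimensional, or even, or that every vertex of Γ lies on an edge with label at least 3. Then $A_\Gamma\cong A_\Lambda$ if and only if Γ and Λ are twist equivalent.*
3. *If Γ is even, then $A_\Gamma\cong A_\Lambda$ if and only if $\Gamma\cong\Lambda$.*

Theorem A is elementary. Theorem B uses Vaskou's classification and two theorems from 2026 preprints, stated in §3: the twist theorem for Coxeter groups [F] and the parabolic intersection theorem [OA]. We do not solve Question 1 for arbitrary graphs.

The plan of recognising dihedral subgroups and then passing to Coxeter groups is Vaskou's. The root computation in §4 is inspired by Krammer's grid argument and by [CH]. Section 7 combines visual splittings [MT] with Stallings folds [BF].

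## 2. Proof of Theorem A

Put $p=q+1$ and $n=p+q$. The product of braid groups $G=B_{2p}\times B_{2q}$ is the Artin group of a complete graph with $4q$ vertices. Let $Y$ be the set of odd-numbered standard generators of the two factors. It consists of $n$ commuting elements. Let $P\subset Y$ be the $p$ elements in the first factor.

Take two copies $(G_i,Y_i,P_i)$, $i=1,2$. Given a bijection $\pi:Y_1\to Y_2$, glue the two graphs by π. Add a vertex $v$ joined exactly to $Y_1$, by edges labelled 2. The resulting graph has $8q-n+1=6q$ vertices, and its Artin group is
$$A_\pi=\langle G_1,G_2,v\mid y=\pi(y),\ vyv^{-1}=y\quad(y\in Y_1)\rangle .$$
The number $t(\pi)=|\pi(P_1)\cap P_2|$ takes every value in $\{1,\dots,p\}$. The theorem follows from two claims.

**Claim 1.** *If $t(\pi)<p$ and $t(\pi')<p$, then $A_\pi\cong A_{\pi'}$.*

The half twist in $\langle\sigma_{2i-1},\sigma_{2i},\sigma_{2i+1}\rangle$ exchanges $\sigma_{2i-1}$ and $\sigma_{2i+1}$ by conjugation, and commutes with the other elements of $Y$. So conjugation in $G_1$ realises every permutation of $Y_1$ preserving $P_1$. Conjugation in $G_2$ realises every permutation preserving $\pi^{-1}(P_2)$. The latter set meets both $P_1$ and its complement, so these permutations generate $\mathrm{Sym}(Y_1)$.

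Choose $g\in\langle G_1,G_2\rangle$ inducing $\pi^{-1}\pi'$, and replace the generator $v$ by $u=gv$. This gives
$$A_\pi=\langle G_1,G_2,u\mid y=\pi(y),\ uyu^{-1}=\pi'(y)\quad(y\in Y_1)\rangle .$$
Replacing $G_2$ by $u^{-1}G_2u$ and $u$ by $u^{-1}$ exchanges π and π′ in this presentation. The claim follows.

**Claim 2.** *The abstract Coxeter group $W_\pi$ determines $t(\pi)$.*

Let $W_i=\mathrm{Sym}_{2p}\times\mathrm{Sym}_{2q}$ be the image of $G_i$, and let $E=(\mathbb Z/2)^n$ be generated by $Y_1$. Then $W_\pi$ is the amalgam of $W_1$, $W_2$ and $E\times\langle v\rangle$ over $E$. Every finite subgroup is conjugate into one of these three groups. Hence the involutions lying in no subgroup of order $|W_1|$ are exactly the conjugates of the elements $ve$, $e\in E$. Killing any one of them gives $W_0=W_1*_EW_2$. So $W_\pi$ determines $W_0$.

Consider two subgroups of order $|W_1|$ that generate $W_0$ and intersect in a group of order $2^n$. They are the stabilisers of two vertices of the Bass–Serre tree. Their intersection is the full stabiliser of every edge on the path between these vertices. By ping-pong, this path is a fundamental domain for the action of $W_0$ on the union of its translates. Since $W_0$ is edge-transitive, the path is a single edge. So the unordered pair is conjugate to $\{W_1,W_2\}$.

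Each $W_i$ has a unique subgroup isomorphic to $\mathrm{Alt}_{2p}$. These two subgroups intersect in the group of even products of elements of $P_1\cap\pi^{-1}(P_2)$, which has order $2^{t(\pi)-1}$. ∎

**Remark.** Twists do not suffice in Theorem B(1) either. Replace the Coxeter diagrams of the two braid groups by tripods of different sizes, with long legs and all labels 5. Mark $p$ commuting generators in the first and $q$ in the second. The Garside element of a diagram edge moves a mark along that edge if no other mark is next to it. Shunting through the branch point realises every permutation of the marks in a tripod, so Claim 1 still holds. A twist can change the graph only if it is along an edge labelled 5. It then reglues the three maximal cliques by a bijection preserving the irreducible components of the clique containing that edge. So $t(\pi)$ is a twist invariant.

## 3. Parabolic subgroups and the moves

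An *Artin basis* of a group $A$ is a subset $S$ on which $A$ has an Artin presentation. We identify $S$ with its labelled graph, and subsets with full subgraphs. A *reflection* is a conjugate of an element of $S$. The *height* is the homomorphism $A\to\mathbb Z$ sending $S$ to 1.

For $X\subset S$, put $A_X=\langle X\rangle$. Its conjugates are *parabolic* subgroups of *rank* $|X|$. The set $X^\perp$ consists of the vertices joined to every element of $X$ by an edge labelled 2. The set $X$ is *spherical* if $W_X$ is finite, and its *components* are those of its Coxeter diagram. An edge is *large* if its label is at least 3, and a vertex is *right-angled* if it lies on no large edge. A *dihedral subgroup* means a conjugate of $A_e$ with $e$ a large edge.

We write $C(\cdot)$ and $N(\cdot)$ for centralisers and normalisers in $A$, $Z(H)$ for the centre of $H$, and $H'$ for its commutator subgroup. The following facts hold for all labelled graphs.

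* **(P1)** [L] $X$ is an Artin basis of $A_X$, and $A_X\cap A_Y=A_{X\cap Y}$.
* **(P2)** [BP] A parabolic subgroup contained in $A_X$ is parabolic in $A_X$. Consequently, proper inclusions of parabolic subgroups increase the rank.
* **(P3)** [OA] Intersections of parabolic subgroups are parabolic.

Let $J\subset S$ be irreducible and spherical. Conjugation by the longest element of $W_J$ permutes $J\cup J^\perp$, and the Garside element of $A_J$ induces the same permutation. If the graph is the union of two full subgraphs meeting in $J\cup J^\perp$, a *twist* reglues them by this permutation.

* **(P4)** [F] Let $S,R$ be Coxeter generating sets of one Coxeter group. Suppose that they are *angle-compatible*: every spherical subset of $S$ with at most two elements has a conjugate in $R$. Then their graphs are related by twists.

A *ribbon* is a bijection $X\to Y$ between subsets of $S$ induced by conjugation in the Coxeter group $W$. By [De], the ribbons are exactly the compositions of restrictions of the above permutations of sets $J\cup J^\perp$. So they can be listed, and they are induced by conjugation in $A$. A ribbon is the identity if the graph is even, or if $X$ is irreducible and not spherical.

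**Lemma 3.1.** *If $gA_Xg^{-1}=A_Y$, then conjugation by $g$ acts on $A_X$ as a ribbon $X\to Y$ followed by an inner automorphism of $A_Y$.*

*Proof.* Let $w\in W$ be the image of $g$, and let $n$ be the shortest element of $W_Yw=wW_X$. Then $nXn^{-1}=Y$, and the positive lift $\tilde n$ also conjugates $X$ to $Y$. The element $g\tilde n^{-1}$ normalises $A_Y$ and lies in the preimage of $W_Y$. This preimage retracts onto $A_Y$, by the $W_Y$-equivariant retraction of Salvetti complexes [GP]. So $g\tilde n^{-1}$ acts on $A_Y$ as its image under the retraction does. ∎

An *assembly* is a finite connected graph with a labelled graph at each vertex. Each edge carries an isomorphism between full subgraphs, possibly empty, of the labelled graphs at its ends. The group of the assembly is the fundamental group of the corresponding graph of Artin groups. Two operations preserve this group:

* *Contracting* a non-loop edge glues the graphs at its ends. The reverse operation is an *expansion*.
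* A *ribbon move* composes the isomorphism on an edge with a ribbon of the graph at one of its ends.

A *rose* is an assembly with one vertex. A labelled graph is thus a rose without loops. Our moves on roses are the following.

* **(M0)** Replace a right-angled vertex $v$, lying in no subgraph carried by a loop, by a loop carrying the identity of its link $\mathrm{lk}(v)$; or do the reverse.
* **(M1)** Make a ribbon move on a loop.
* **(M2)** Expand the vertex into an edge, make a ribbon move on this edge, and contract it.
* **(M3)** Expand the vertex into an edge, and contract another non-loop edge that carries an isomorphic subgraph.

Twists are instances of (M2). Claim 1 used (M0), (M1) and (M3).

Count each loop as a right-angled vertex joined to its subgraph. Then the moves preserve the number of vertices and the number of edges with each label. Hence the equivalence class of a graph is finite and computable.

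## 4. Geometry of locally reducible Artin groups

In this section $S$ is locally reducible. Every component of a spherical subset is then a vertex or a large edge.

### Dihedral groups

Let $H=\langle a,b\rangle$ be dihedral with label $m$ and centre $\langle z\rangle$. The quotient $\bar H=H/\langle z\rangle$ is $\mathbb Z/2*\mathbb Z/m$ for odd $m$, and $\mathbb Z*\mathbb Z/(m/2)$ for even $m$. It determines $m$, and its nontrivial elements have cyclic centralisers. We use these standard facts.

* **(D1)** $H'$ is free and non-abelian, embeds in $\bar H$, and lies in the subgroup generated by the roots of $z$. Non-central elements have abelian centralisers. If two commuting subgroups generate $H$, one is central.
* **(D2)** A reflection $\sigma\in H$ generates a maximal cyclic subgroup of $\bar H$. For $k\neq0$ we have $C_H(\sigma^k)=\langle\sigma\rangle\times\langle z\rangle$. By comparing heights, σ is the only reflection in this group.
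* **(D3)** An automorphism of $H$ acting trivially on $H/H'$ is inner [GHMR].
* **(D4)** If $H\times B=N_1\times N_2$, then $H'\subset N_1'$ or $H'\subset N_2'$.

For (D4), apply (D1) to the projections of the $N_i$ to $H$. One of the $N_i$, say $N_2$, commutes with $H$, and then $H\subset N_1\times Z(N_2)$.

### The Deligne complex

Let $K$ be the Davis chamber. For $y\in K$, let $T(y)\subset S$ be the spherical set of generators fixing $y$. The Deligne complex is $\mathbb D=(A\times K)/\!\sim$, where $(g,y)\sim(h,y)$ if $g^{-1}h\in A_{T(y)}$. Replacing $A$ by $W$ gives the Davis complex Σ.

Both complexes are CAT(0) in the Moussong metric; for $\mathbb D$ this is [C1, Theorem 3.2]. Orbits in $\mathbb D$ are discrete, and every element is elliptic or hyperbolic [Br]. The $K(\pi,1)$ conjecture holds for $A$ and its parabolic subgroups [CD, C1]. Hence $Z(A_X)$ is the product of the centres of the spherical components of $X$ [JS].

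The stabiliser of $[g,y]$ is the product of the groups $gA_{T_i}g^{-1}$, where the $T_i$ are the components of $T(y)$. We call these the *factors* of the point, and $T_i$ their *types*. Near the point, $\mathbb D$ is the metric product of the face of $K$ fixed by $T(y)$ and one cone for each factor:

* For a cyclic factor, the cone is a union of rays with a common origin.
* For a dihedral factor $\langle a,b\rangle$, it is the Euclidean cone on the *coset graph*. Its vertices are the cosets of $\langle a\rangle$ and $\langle b\rangle$. Its edges are the group elements and have length $\pi/m$.

Nontrivial elements fix no edge of the coset graph, and nontrivial central elements fix no vertex.

We will use a standard fact about a convex Euclidean subset of a product of CAT(0) spaces: its projection to each factor is an affine map followed by an isometric embedding. Indeed, parallel segments project to parallel segments, so the metric pulls back to a seminorm, and the CAT(0) inequality makes this seminorm Euclidean.

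Let $g$ be elliptic, and write it as a product of components in the factors of a fixed point. To each nontrivial component associate $\langle\sigma\rangle$ if it is a power of a reflection σ, and the dihedral factor containing it otherwise. These subgroups form the *support* $\mathrm{supp}(g)$.

By (D2) and the local product structure, the support is locally constant on the convex set $\mathrm{Fix}(g)$. It therefore depends only on $g$. The set $\mathrm{Fix}(g)$ is the common fixed set of the members of the support. For $k\ne0$, the element $g^k$ has the same support and the same fixed set as $g$.

A *Euclidean triangle* is a triangle $\Delta\subset S$ labelled $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. The group $A_\Delta$ has trivial centre and cohomological dimension 2.

**Lemma 4.1.** *Let $H=A_e$ be dihedral with centre $\langle z\rangle$, and let $B=A_{e^\perp}$.*

1. *$N(H)=N(H')=C(z^k)=H\times B$ for $k\neq0$, and $C(H')=\langle z\rangle\times B$.*
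2. *If $H\in\mathrm{supp}(g)$, then $C(g)\subset N(H)$.*
3. *The group $\hat H:=C(C(H'))=H\times Z(B)$ fixes a point, and all roots of its elements lie in $N(H)$.*
4. *For a Euclidean triangle Δ, we have $N(A_\Delta)=A_\Delta\times A_{\Delta^\perp}$.*

*Proof.* Since $\mathrm{supp}(z)=\{H\}$, the group $H$ is a factor of every point $[g,y]$ of the connected set $\mathrm{Fix}(H)$. Its type is locally constant, so $T(y)\subset e\cup e^\perp$. The coset $gA_{e\cup e^\perp}$ is therefore well defined and constant on $\mathrm{Fix}(H)$. This gives $N(H)=H\times B$.

The group $C(g)$ permutes the dihedral members of $\mathrm{supp}(g)$ and preserves their types, which are distinct. This proves (2). The rest of (1) follows, because $H'$ contains elements with support $\{H\}$.

The group $\hat H$ lies in a spherical parabolic subgroup of $N(H)$. This subgroup is a point stabiliser, so it is closed under roots. This proves (3).

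By Lemma 3.1, $N(A_\Delta)=A_\Delta C(A_\Delta)$. Applying (1) to two large edges of Δ and using (P1) gives $C(A_\Delta)\subset A_{\Delta\cup\Delta^\perp}$. This proves (4). ∎

### Axes and flats

A geodesic line *crosses* a factor of one of its points if that factor does not fix a neighbourhood of the point in the line.

**Lemma 4.2.** *Let $z$ be hyperbolic with axis λ. Let $X$ be the union of the types of the factors crossed by λ. For a component Δ of $X$, let $\Pi_\Delta(z)$ be generated by the crossed factors whose types lie in Δ. Then $\Pi_\Delta(z)$ is conjugate to $A_\Delta$. Both $X$ and $\Pi_\Delta(z)$ are independent of λ, so $C(z)$ normalises $\Pi_\Delta(z)$.*

*Proof.* We may assume that λ meets the base chamber. Follow λ in either direction. It passes through chambers $g_jK$, where $g_0=1$ and $g_j^{-1}g_{j+1}$ is generated by the types crossed at the transition. In particular $g_j\in A_\Delta\times A_{X\setminus\Delta}$. By induction, the factors with type in Δ crossed so far generate the standard parabolic subgroup on the union of their types. Thus $\Pi_\Delta(z)=A_\Delta$.

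Two axes bound a flat strip on which $z$ acts cocompactly. So it suffices to compare λ with a nearby parallel line μ, in the product chart at a point of λ. Let $Q$ be a factor of that point.

If λ does not cross $Q$, both lines project to points in its cone. If λ crosses $Q$, then either μ crosses $Q$ too, or the strip projects onto a flat half-disc. In the last case $Q$ is dihedral, and the half-disc is the cone on a path of length π in the coset graph. Then μ crosses the stabilisers of at least $m-1\ge2$ consecutive vertices of that path, and these generate $Q$. So the two lines contribute the same types and the same subgroup. ∎

**Proposition 4.3.** *Let $E=\langle z,h\rangle\cong\mathbb Z^2$ with $z$ hyperbolic. Suppose that*
$$C(g)\subset C(z)\quad\text{for all }g\in E\setminus\langle z\rangle.\tag{†}$$
*Then, for some Euclidean triangle Δ, the group $\Pi_\Delta(z)$ is defined and is centralised by no nontrivial element of $E$.*

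*Proof.* The group $E$ acts cocompactly by translations on a flat $F\subset\mathbb D$ of dimension 1 or 2. If the dimension is 1, the action has a nontrivial kernel. We first observe:

(∗) *A factor $Q$ of a point of $F$ that is normalised by some $g\in E\setminus\langle z\rangle$ fixes $F$.*

Indeed, the positive generator ζ of $Z(Q)$ commutes with $g$, by heights, and hence with $z$. So the convex set $\mathrm{Fix}(\zeta)=\mathrm{Fix}(Q)$ contains an orbit in $F$ of a finite-index subgroup of $E$.

If $F$ were a line, applying (∗) to an element of the kernel would show that $F$ crosses no factor. Then $F$ would lie in one chamber, which is bounded. So $F$ is a plane.

*Step 1: the singular lines.* Let $Q$ be a factor of $y\in F$, and project a small disc about $y$ to the cone of $Q$.

* If the projection has rank 0, then $Q$ fixes the disc.
* If it has rank 1, then $Q$ fixes exactly a diameter. We call this a *mirror* if $Q$ is cyclic, and a *crease* if $Q$ is dihedral.
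* If it has rank 2, then $Q$ is dihedral and the image is part of the cone on a $2m$-cycle. We get $2m$ rays fixed by reflections of alternating types. They form $m$ straight lines, also called mirrors. We call $y$ a *node* of these $m$ mirrors.

Coincident lines coming from different factors are counted separately. This local description shows that mirrors and creases extend to complete lines. They form a locally finite $E$-invariant family, so each is preserved by a nontrivial element of $E$.

Along a crease, or a mirror without nodes, the associated factor is constant. By (∗), every such line is parallel to the axes of $z$. A generic axis of $z$ in $F$ is unbounded, so it crosses a mirror, and that mirror must have a node.

Fix a node, with dihedral factor $Q$. Choose an axis $\lambda\subset F$ passing close to it. We take λ to be neither a mirror nor a crease, and to avoid all points where two such lines cross.

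*Step 2: roots.* There is a locally constant function $w$ from the complement of the mirrors to $W$ that is multiplied on the right by $s$ on crossing a mirror of type $s$. To see this, go around a point of $F$. Different factors contribute commuting words, each of the form $1$, $s^2$ or $(st)^m$. Normalise $w$ to equal 1 at a point of λ. Since $E$ preserves types, there is a homomorphism $\rho:E\to W$ with $w(gy)=\rho(g)w(y)$.

Use the standard reflection representation of $W$, with unit simple roots $\alpha_s$. Give a co-oriented mirror the root $w\alpha_s$, where $s$ is its local type and $w$ is the value on its negative side. This root is constant along the mirror. Types of other factors fix $\alpha_s$, and at a node we use the dihedral identity that the alternating word $tst\cdots$ of length $m-1$ sends the simple root of the next letter to $\alpha_s$.

If two mirrors meet, their roots belong to a finite parabolic subgroup. Their inner product then has absolute value at most 1.

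*Step 3: an affine subdiagram.* Take three mirrors of our node, with roots α, β and $\gamma=c\alpha+d\beta$, where $cd\ne0$. Choose the first two not parallel to λ. Choose nontrivial $u,v\in E$ such that $u$, $v$ and $uv$ preserve the three mirrors respectively. From $\rho(uv)\gamma=\gamma$ we get
$$\nu:=\rho(v)\alpha-\alpha=-\tfrac dc\,(\rho(u)\beta-\beta).$$
The first expression is fixed by $\rho(u)$ and the second by $\rho(v)$. Hence
$$\rho(v^j)\alpha=\alpha+j\nu,\qquad \rho(u^j)\beta=\beta-j\tfrac cd\,\nu\qquad(j\in\mathbb Z).$$

Send $y\in\lambda$ to the point of the chamber $w(y)K\subset\Sigma$ with the same image in $K$. Since λ crosses only cyclic factors, the product charts show that this is a local geodesic, hence a geodesic. It crosses the wall of each root $\alpha+j\nu$ transversally, at a different point for each $j$. Walls are convex, so $\nu\ne0$.

Let $X$ be the set of types crossed by λ. The roots of the mirrors crossed by λ are roots of $W_X$, and they span the same space as the $\alpha_s$, $s\in X$. Each such mirror meets all translates of the first chosen mirror or all translates of the second. The bound on inner products forces its root to be orthogonal to ν. Thus $(\nu,\alpha_s)=0$ for all $s\in X$.

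All the vectors $\alpha+j\nu$ and $\beta-j\frac cd\nu$ are roots of $W_X$. Therefore α, β and ν are supported in one component Δ of $X$, and the coefficients of ν have one sign. By the Perron–Frobenius theorem, Δ is affine.

It has at least three vertices, because α and β span a positive definite plane. An irreducible affine diagram with more than three vertices contains an irreducible spherical triple. So Δ is a Euclidean triangle.

As λ passes close to the node, $Q\subset\Pi_\Delta(z)$. The convex set $F\cap\mathrm{Fix}(Q)$ is a single point, so no nontrivial element of $E$ centralises $Q$. ∎

## 5. Recognising dihedral subgroups

From now on $S$ and $R$ are Artin bases of the same group $A$, and $R$ is locally reducible.

**Proposition 5.1.** *$S$ is locally reducible.*

*Proof.* Otherwise let $H$ be generated by an irreducible spherical triple in $S$, and let $Z(H)=\langle z\rangle$. The element $z$ lies in a subgroup $\mathbb Z^3$ of $H$, and $H/\langle z\rangle$ is acylindrically hyperbolic [CW]. In such a group, a finite intersection of infinite normal subgroups contains a non-abelian free group of loxodromic elements, and loxodromic elements have virtually cyclic centralisers [Os].

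Use the Deligne complex of $R$. If $z$ is elliptic, let $\Pi_1,\dots,\Pi_k$ be the dihedral members of its support. If $z$ is hyperbolic, let them be those groups $\Pi_\Delta(z)$, with Δ a Euclidean triangle, that no nontrivial power of $z$ centralises.

In both cases $H$ normalises $\Pi_i$. Lemma 4.1 gives a projection $H\to\Pi_i$, which is injective on $\langle z\rangle$. Since $\Pi_i$ contains no $\mathbb Z^3$, its kernel $K_i$ has infinite image in $H/\langle z\rangle$. Taking commutators of lifts from the intersection of these images, we see that $K_0=H'\cap\bigcap K_i$ is non-abelian and contains an element $h$ with loxodromic image.

Suppose that $z$ is elliptic. The product of the three generators of $H$ is a root of $z$, and killing it makes $H$ abelian. So $H'$ lies in the group generated by the roots of $z$, and hence in the product of the members of $\mathrm{supp}(z)$. Then $K_0$ is abelian, a contradiction.

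Suppose that $z$ is hyperbolic, and let $g=z^ih^j$ with $j\ne0$. Every element of a proper parabolic subgroup of $H$ has a power whose centraliser in $H/\langle z\rangle$ contains $\mathbb Z^2$. So $H$ is the smallest $S$-parabolic subgroup containing $g$, by (P2) and (P3). Thus $C(g)\subset N(H)\subset C(z)$. By Proposition 4.3, $h$ fails to centralise some $\Pi_i$. This contradicts $h\in K_i$. ∎

Let $\Pi=\langle a,s,b\rangle$ be a parabolic subgroup with $m_{as}=m_{sb}=4$ and $m_{ab}=2$. The element $(asb)^2$ commutes with $s$, and $sasb$ commutes with $a$. Hence
$$\theta:\quad a\mapsto a,\quad s\mapsto s,\quad b\mapsto(sasb)^{-1}$$
is an endomorphism of Π. Its square is conjugation by $(sa)^2$, so it is an automorphism.

We call the Π-conjugates of $\theta\langle s,b\rangle=\langle s,asb\rangle$ the *exotic* subgroups of Π. By Lemma 4.1, $\langle s,asb\rangle$ is the centraliser in Π of every nontrivial power of $(asb)^2$. Since $asb$ and $bsa$ are conjugate, the definition is symmetric in $a$ and $b$.

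For Euclidean triangles, Vaskou's classification [V, Theorem D] says the following. A subgroup of $A_\Delta$ isomorphic to a non-abelian dihedral Artin group lies in a dihedral subgroup, or in an exotic subgroup, or is conjugate into one of these groups:

* $\langle b,abc\rangle$, where all labels are 3;
* $\langle b,cbcac^{-1}\rangle$ or $\langle c,acbcb\rangle$, where $(m_{ab},m_{ac},m_{bc})=(2,3,6)$.

In each listed group the square of the second generator is central.

**Proposition 5.2.** *Let $H$ be $S$-dihedral. Either $H'=L'$ for an $R$-dihedral subgroup $L$, or there is an exotic subgroup $L$ of an $R$-parabolic subgroup Π of type $(2,4,4)$ such that*
$$H'=L',\qquad N(H)=L\times C(\Pi),\qquad \hat H=L\times Z(C(\Pi)).$$

*Proof.* Write $Z(H)=\langle z\rangle$ and $N=C(z)=H\times B$. Use the Deligne complex of $R$.

Suppose that $z$ is elliptic. By (D1), $H'$ lies in the product of the members of $\mathrm{supp}(z)$. So it has non-abelian projection to some dihedral member $L$. The $L$-component of $z$ is then central, so $L\subset N\subset N(L)$. Thus $L$ is a direct factor of $N$. Applying (D4) to $H$ and then to $L$ gives $H'=L'$.

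Suppose that $z$ is hyperbolic. Choose $h\in H'$ such that no nontrivial power of $h$ is conjugate in $\bar H$ to a power of a standard generator. For $j\ne0$, the $S$-support of $z^ih^j$ is $\{H\}$, so (†) holds. Let Π be the subgroup given by Proposition 4.3.

We have $N\subset\Pi\times C(\Pi)$. So $N=N_1\times N_2$, where $N_1\subset\Pi$ and $N_2\subset C(\Pi)$ are the centralisers of the two components of $z$. Since $h$ does not centralise Π, (D4) gives $H'\subset N_1$. Hence $C(\Pi)\subset C(H')\subset N$, and $N_2=C(\Pi)$. The projection $H\to\Pi$ is injective, because it is injective on $H'$ and on $\langle z\rangle$.

The group $Z_0=C_\Pi(H')$ lies in $N_1$, and the Π-component of $z$ is central in it. Since $Z_0\times H'\subset\Pi$ has cohomological dimension at most 2, $Z_0$ is free. So $Z_0$ is infinite cyclic. The group $N_1$ normalises $Z_0$ and centralises a nontrivial element of it, so it centralises $Z_0$. As $C(H')=Z_0\times C(\Pi)$, we get $N_1\subset\hat H$. By Lemma 4.1:

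(∗∗) *$N_1'=H'$, the group $N_1$ is closed under roots in Π, and it is the centraliser in Π of every nontrivial element of $Z_0$.*

Apply Vaskou's classification to the image of $H$ in Π. If it lies in a dihedral or exotic subgroup $L$, then $Z(L)\subset Z_0$, so $N_1=L$ and we are done. We exclude the other cases using two elements $x_1,x_2$.

* For $(3,3,3)$ take $x_1=abc$ and $x_2=acb$. Then $x_1^2x_2^2=(abcb)^3=x_2^2x_1^2$.
* For $(2,3,6)$ take $x_1=a(cbcac^{-1})a^{-1}$ and $x_2=acbcb$. Then $x_1^2=x_2c$, which commutes with $x_2^2$.

In both cases $x_1$ and $x_2$ map to glide reflections of the Euclidean plane, with axes parallel to the mirrors of $b$ and $c$ respectively. So neither commutes with the square of the other. After conjugation, $x_i^2\in Z_0$ for some $i$. For the other index $j$ we then have $x_j^2\in N_1$ but $x_j\notin N_1$. This contradicts (∗∗). ∎

Let $\mathcal H(S)$ be the set of commutator subgroups of $S$-dihedral subgroups.

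**Proposition 5.3.** *After replacing $S$ and $R$ by their images under automorphisms of $A$, we have $\mathcal H(S)=\mathcal H(R)$.*

*Proof.* We show that if the two sets differ, their number of common conjugacy classes can be increased. This number is bounded by the number of large edges.

By symmetry, suppose that $P_3$ is $S$-dihedral and $P_3'\notin\mathcal H(R)$. After conjugation, Proposition 5.2 gives a triangle $\Delta=\{a,s,b\}\subset R$ with $P_3'=H_3'$ and $H_3\subset\hat P_3$, where
$$\Pi=A_\Delta,\quad H_1=\langle a,s\rangle,\quad H_2=\langle s,b\rangle,\quad H_3=\langle s,asb\rangle .$$

*Step 1: $H_1'$ and $H_2'$ are not both in $\mathcal H(S)$.* Suppose that $H_i'=P_i'$ with $P_i$ $S$-dihedral, for $i=1,2$. Then $H_i\subset\hat P_i$. Work in the Deligne complex of $S$.

The elements $z_1=(as)^2$ and $z_2=(sb)^2$ commute with $s$, and $z_1z_2=(asb)^2s^2\in H_3$. So $z_1z_2$ fixes a point $p\in\mathrm{Fix}(s)$. Put $q=z_2p=z_1^{-1}p$.

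The sets $F_i=\mathrm{Fix}(s)\cap\mathrm{Fix}(P_i)$, $i=1,2$, are nonempty, closed and convex. They are disjoint, because $P_1$ and $P_2$ are distinct and do not commute. Since $z_i$ preserves $F_i$,
$$d(p,F_i)=d(q,F_i)\qquad(i=1,2).\tag{1}$$

For $y\in\mathrm{Fix}(s)\setminus F_i$, the shortest segment from $\mathrm{Fix}(P_i)$ to $y$ leaves $\mathrm{Fix}(P_i)$ orthogonally. Its direction is a point $\xi_i(y)$ of the coset graph of $P_i$, depending continuously on $y$. This point is fixed by the $P_i$-component of $s$, which is nontrivial. So it is a vertex, and $\xi_i$ is locally constant.

The $P_i$-component of $z_i$ is central. It is nontrivial, since $z_i$ is the square of a non-central element of $\hat P_i$. Hence $\xi_i(z_iy)\neq\xi_i(y)$.

It follows that $[p,q]$ meets both $F_1$ and $F_2$. Say it meets $F_i$ first and $F_j$ second. By (1), neither $p$ nor $q$ lies in either set. The constant value of $\xi_i$ on $F_j$ is $\xi_i(q)\ne\xi_i(p)$. So every geodesic from $p$ to $F_j$ meets $F_i$, and $d(p,F_i)<d(p,F_j)$. Likewise $d(q,F_j)<d(q,F_i)$. This contradicts (1).

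We may therefore assume that $H_2'\notin\mathcal H(S)$.

*Step 2: every neighbour of $b$ lies in $\Delta\cup\Delta^\perp$.* Apply Proposition 5.2 to $H_2$, with the bases exchanged. It gives an $S$-parabolic subgroup Ω of type $(2,4,4)$ and an exotic subgroup $L\subset\Omega$ with $\hat H_2=L\times Z(C(\Omega))$.

Map $L$ to the Euclidean reflection group of Ω. Its image is generated by a glide reflection and a reflection with parallel axis. Displacement along this axis, normalised and reduced modulo 2, defines a surjection $\bar L\to\mathbb Z/2$ that kills all $S$-elliptic elements.

The $L$-components of $s$ and $b$ generate $\bar L$. That of $s$ is $S$-elliptic, because $s\in\hat P_3$ and $Z(C(\Omega))$ are elliptic. So that of $b$ is hyperbolic. The smallest $S$-parabolic subgroup containing $b$ is therefore the product of Ω and a spherical group. Its only nontrivial centreless parabolic subgroup is Ω. Hence
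$$C(b)\subset N(\Omega)=\Omega\times C(\Omega).$$

Since $a\in C(b)$, we get $\Pi\subset N(\Omega)$. The $C(\Omega)$-components of $s$ and $b$ are central, so $\Pi'\subset\Omega$. In particular $P_3'\subset\Omega$, and by (P2) and (P3), $P_3$ is a dihedral subgroup of Ω.

The situation is now symmetric: we can exchange $(R,\Pi,H_2)$ and $(S,\Omega,P_3)$, and the same argument gives $\Omega\subset N(\Pi)$. Also $C(\Omega)$ centralises $H_1'$ and $H_2'$, so it lies in $N(H_1)\cap N(H_2)\subset N(\Pi)$. Thus $C(b)\subset A_{\Delta\cup\Delta^\perp}$.

For a neighbour $r$ of $b$, either $r$ or the centre of $\langle b,r\rangle$ lies in $C(b)$. By (P1), $r\in\Delta\cup\Delta^\perp$.

*Step 3.* By Step 2, θ extends to an automorphism of $A$ fixing $R\setminus\{b\}$. Applying it to $R$ replaces the conjugacy class of $H_2'$ in $\mathcal H(R)$ by that of $H_3'$, and changes no other class. ∎

## 6. Vertices on large edges

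Call an element of one basis *matched* if it or its inverse is a reflection for the other basis. Say that $S$ and $R$ *agree on large edges* if, for each large edge $\{a,b\}$ of either basis, $\{a,b\}$ or $\{a^{-1},b^{-1}\}$ is conjugate to a large edge of the other.

**Proposition 6.1.** *If $\mathcal H(S)=\mathcal H(R)$, then some automorphic image of $S$ agrees with $R$ on large edges.*

Let $H=A_e$ be dihedral. Call a reflection of $H$ *exposed* if it is $H$-conjugate to an end of $e$ having a neighbour outside $e\cup e^\perp$. Call the ends of $e$ that are not exposed *hidden*. A hidden vertex lies on no other large edge.

**Lemma 6.2.** *If $\sigma\in H$ is exposed, then $C(\sigma)\not\subset N(H)$. Conversely, suppose that $g\in\hat H$ is non-central and $C(g)\not\subset N(H)$. Then the $H$-component of $g$ is a power of an exposed reflection.*

*Proof.* Suppose that $a\in e$ has a neighbour $r\notin e\cup e^\perp$. Then $r$ or the centre of $\langle a,r\rangle$ commutes with $a$ and does not lie in $N(H)$.

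For the converse, Lemma 4.1(2) shows that the component is a power of a reflection σ. Suppose that σ is not exposed, and let $I$ be the set of ends of $e$ that are $H$-conjugate to it. Then $A$ is the amalgam of $N(H)$ and $A_{S\setminus I}$ over $A_{(e\cup e^\perp)\setminus I}$. The exponent sum of $g\in N(H)$ in the letters $I$ is nonzero. So $g$ fixes exactly one vertex of the Bass–Serre tree, and $C(g)\subset N(H)$. ∎

*Proof of Proposition 6.1.* Let $H$ be $S$-dihedral and $L$ be $R$-dihedral, with $H'=L'$. Then $N(H)=N(L)$ and $\hat H=\hat L$. Dividing by the centre gives $\bar H=\bar L$, so the labels agree. Lemma 6.2 and (D2) give a bijection $\sigma\leftrightarrow\tau$ between the exposed reflections of $H$ and $L$, such that
$$\tau^{\pm1}=\sigma\kappa,\qquad\kappa\in Z(A_{e^\perp})\quad\text{when }H=A_e,\tag{2}$$
and symmetrically. In particular, $\langle\tau\rangle$ belongs to the $R$-support of σ.

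*Step 1: exposed vertices.* Let $a\in e$ be exposed, and take κ from (2) with $\sigma=a$. The centraliser $C(a)$ permutes the $R$-support of $a$. So a finite-index subgroup of $C(a)$ commutes with τ, and hence with κ.

The $S$-support of κ consists of groups $A_\omega$, where ω is a spherical component of $e^\perp$. For each such ω, the vertex $x=a$ has the following property:

(‡) *$x\in\omega^\perp$, and a finite-index subgroup of $C(x)$ normalises $A_\omega$.*

Suppose that $x$ satisfies (‡), and let $r$ be a neighbour of $x$.

* If $m_{xr}=2$, then a power of $r$ normalises $A_\omega$. So $r\in\omega\cup\omega^\perp$.
* If $m_{xr}\ge3$, then a nontrivial central element of $\langle x,r\rangle$ normalises $A_\omega$. By Lemma 4.1(1) and (P1), $\{x,r\}\subset\omega^\perp$.

If $m_{xr}$ is odd, then $r$ is conjugate to $x$ in $\langle x,r\rangle$, so $r$ also satisfies (‡).

Let $X$ be the set of vertices joined to $a$ by paths with odd labels. We have shown that κ commutes with $X$ and all its neighbours, and that $\kappa\in A_{S\setminus X}$. Hence $x\mapsto x\kappa$ for $x\in X$, with the other generators fixed, defines an automorphism. Its inverse is $x\mapsto x\kappa^{-1}$.

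This automorphism preserves $\mathcal H(S)$ and makes all of $X$ matched. Repeating, we match every exposed vertex. By (2), the exposed reflections of $H$ and $L$ now coincide up to inversion. In particular, $H=L$ if both ends of $e$ are exposed.

*Step 2: hidden vertices.* Let $e$ have a hidden end. Put $Y=e\cup e^\perp$ and $G=A_Y=N(A_e)$. After conjugating $R$, the group $G$ is a standard parabolic subgroup for both bases. Let $M=Z(G)$, and let $H_1,\dots,H_k$ be the groups of the components of $Y$ that are large edges.

Let $L_i$ be $R$-dihedral with $L_i'=H_i'$. Then $L_iM=H_iM$, and $L_i$ is normal in $G$. By (P2) and symmetry, the $L_i$ are exactly the dihedral components of $G$ for $R$. So $G_0=MH_1\cdots H_k$ is the product of the spherical components of $G$ for either basis.

Call a spherical component *loose* if it is

* a single vertex $t$ with $C(t)=G$, or
* a large edge $f$ with a hidden end and $N(A_f)=G$.

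Call the other spherical components *tight*. The group $H_i$ is loose exactly when $L_i$ is.

Let $M_0\subset M$ be generated by the centres of the tight components. We claim that $M_0$ is the same for both bases. An element of $M$ has centraliser $G$ as soon as it involves a component whose own centre has centraliser $G$. For an edge this is Lemma 4.1(2). For a vertex $t$, which is then right-angled, it follows from the HNN splitting with stable letter $t$.

So the elements of $M$ with centraliser larger than $G$ generate the product of the centres of those components whose centres have centraliser larger than $G$. The remaining tight components are edges with two exposed ends, for which $H_i=L_i$. This proves the claim.

Let $G_{\rm t}$ and $G_{\rm l}$ be the products of the tight and loose components for $S$. Let $G_{\rm l}^R$ be the product of the loose components for $R$. The groups $G_{\rm t}$ and $G_{\rm l}^R$ commute, their images generate $G_0/M$, and $M=M_0\times Z(G_{\rm l}^R)$. Therefore
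$$G_{\rm t}\times G_{\rm l}=G_0=G_{\rm t}\times G_{\rm l}^R .$$
Comparing ranks of centres shows that both bases have the same number of loose single vertices.

Choose an isomorphism $G_{\rm l}\to G_{\rm l}^R$ that sends generators to $R$-reflections or their inverses, and each loose $H_i$ to $L_i$. If such an $H_i$ has an exposed end, that end is already a reflection of $L_i$ up to inversion. We can therefore choose the isomorphism to fix it.

Extend by the identity on the other components of $G$. The only generators moved have all their neighbours in $Y$, so this extends to an automorphism of $A$ fixing all other generators. It preserves $\mathcal H(S)$. It makes each loose $H_i$ equal to $L_i$, with matched generators, and leaves the other large edges unchanged.

After repeating this, every large edge $\{a,b\}\subset S$ consists of matched vertices and generates an $R$-dihedral subgroup $L$. Consider the automorphism of $L$ taking its standard generators to $a,b$. It acts on $L/L'$ by a signed permutation and preserves the centre. By (D3) it is inner, up to exchanging the generators and inverting both. So $S$ and $R$ agree on large edges. ∎

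## 7. Right-angled vertices

The argument of this section does not use local reducibility.

**Proposition 7.1.** *Suppose that $S$ and $R$ agree on large edges and that some vertex is unmatched. Then $A$ has an Artin basis $S^*$ which agrees with $R$ on large edges, has fewer unmatched vertices than $S$, and whose graph is related to that of $S$ by (M0)–(M3).*

*Suppose in addition that, for every right-angled $u\in R$, the only ribbon $\mathrm{lk}(u)\to\mathrm{lk}(u)$ is the identity. Then the graphs of $S$ and $S^*$ are twist equivalent.*

*Proof.* All unmatched vertices are right-angled. A right-angled vertex $v$ of either basis is the stable letter of an HNN splitting of $A$ over $A_{\mathrm{lk}(v)}$. Let $T_v$ be its Bass–Serre tree, and let $\chi_v:A\to\mathbb Z$ be the exponent sum of $v$.

The stabiliser of the oriented axis of $v$ is $C(v)=\langle v\rangle\times A_{\mathrm{lk}(v)}$. So $C(g)\subset C(v)$ whenever $g\in C(v)$ and $\chi_v(g)\ne0$.

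*Step 1: vertices with conjugate links.* Form a directed graph on the unmatched vertices of both bases. Draw an arrow $x\to y$ if $x$ and $y$ belong to different bases and $x$ is hyperbolic in $T_y$. Choose a strongly connected component that no arrow enters from outside. Write it as $V\sqcup U$, with $V\subset S$ and $U\subset R$.

Every element of $S\setminus V$, matched or not, is elliptic in $T_u$ for all $u\in U$. The symmetric statement also holds. Hence $(\chi_v)_{v\in V}$ and $(\chi_u)_{u\in U}$ have the same kernel $A_0$, and $|V|=|U|>0$. For $x\in V\cup U$, put
$$D(x)=C(x)\cap A_0\subset A_{\mathrm{lk}(x)}.$$

Let $v\to u$ be an arrow in the component. The group $C(v)$ acts by translations on the axis of $v$ in $T_u$. Its generators outside $V$ act trivially, so $D(v)$ fixes this axis. Thus $D(v)$ is conjugate into $D(u)$. By strong connectivity, each of the groups $D(x)$ is conjugate into each of the others.

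Suppose that $v,v_1\in V$ are adjacent. If $r\ne v_1$ were a neighbour of $v$ but not of $v_1$, then $[r,v_1]\in D(v)$ would be hyperbolic in $T_{v_1}$. This is impossible, because $D(v_1)$ is elliptic there. So adjacent vertices of $V$ have equal stars.

It follows that $V$ is a disjoint union of cliques and that $D(v)=A_{\mathrm{lk}(v)\setminus V}$. The same holds for $U$. By (P2), no $D(x)$ is properly contained in a conjugate of itself. So all the inclusions above are equalities, and all the groups $D(x)$ are conjugate to one group $D$.

*Step 2: cliques with more than one vertex.* Suppose that $v$ lies in one of these cliques $V_1\subset V$, with $|V_1|\ge2$. Choose an arrow $v\to u$, with $u$ in the clique $U_1\subset U$. Conjugate $R$ so that the axis of $v$ contains the edge of $T_u$ stabilised by $A_{\mathrm{lk}(u)}$. We may then take $D=D(v)=D(u)$.

Some nontrivial $k\in\langle V_1\rangle$ fixes the axis, so $k\in A_{\mathrm{lk}(u)}$. Since $k\notin A_0$, it has nonzero exponent sum in a letter of $U_1$. Thus $C(v)\subset C(k)\subset C(u)$. In particular $v$ commutes with $U_1$, which is central in $C(u)$. Hence
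$$D\times\langle V_1\rangle=C(v)=C(u)=D\times\langle U_1\rangle .$$
If instead $U$ contains an edge, the symmetric argument gives such an equality.

In either case, a bijection $V_1\to U_1$ extends to an automorphism of $A$ fixing $S\setminus V_1$. The image of $S$ is the required $S^*$.

From now on $V$ and $U$ contain no edges. Let $T$ be the Bass–Serre tree of the multiple HNN splitting of $A$ with vertex group $A_{R\setminus U}$ and stable letters $U$. Its edge stabilisers are conjugate to $D$. The elements of $S\setminus V$ are elliptic in $T$, and those of $V$ are hyperbolic.

*Step 3: an assembly mapping to $T$.* Adjacent elements of $S\setminus V$ have a common fixed vertex in $T$. For commuting elements this is automatic, and for large edges it follows from the hypothesis.

Choose a finite subtree of $T$ containing a fixed vertex for each vertex and each edge of $S\setminus V$. Require it also to contain a vertex $x_v$ on the axis of each $v\in V$. Label each vertex and edge of this subtree by the set of elements of $S\setminus V$ fixing it. This gives an assembly that contracts to the graph $S\setminus V$.

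The group $D(v)=A_{\mathrm{lk}(v)}$ fixes the axis of $v$. Attach at $x_v$ a cycle of length $d(x_v,vx_v)$ carrying $\mathrm{lk}(v)$ throughout. The resulting assembly contracts to the rose obtained from $S$ by applying (M0) to $V$. Its Bass–Serre tree $\tilde T$ has an equivariant map $f:\tilde T\to T$ sending edges to edges.

*Step 4: folding.* At every stage below, $D$ is a parabolic subgroup of a vertex stabiliser of $\tilde T$. Apply (P2) and (P3) successively along a path in $\tilde T$. They show that a conjugate of $D$ meets every vertex stabiliser $G_x$ in a parabolic subgroup of $G_x$, of rank at most that of $D$.

For an edge ε at $x$, put $P=G_x\cap\mathrm{Stab}(f\varepsilon)$. Suppose that $G_\varepsilon\neq P$. By (P2) and Lemma 3.1, a ribbon move makes both groups standard, say $G_\varepsilon=A_X$ and $P=A_Y$ with $X\subsetneq Y$. Subdivide the edge by a vertex carrying $Y$, with $Y$ on the half next to $x$. Then contract the other half.

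This enlarges the edge group to $P$, and $f$ descends to the new tree. Since ranks are bounded, finitely many such operations give $G_\varepsilon=G_x\cap\mathrm{Stab}(f\varepsilon)$ for all $x$ and ε.

If $f$ is still not injective, two edges at some vertex $x$ have the same image. They have the same stabiliser, and they lie in different $G_x$-orbits. Since $A$ acts on $T$ without inversions, they lie in different $A$-orbits.

Their other endpoints also lie in different orbits. Otherwise, identifying the edges would reduce the first Betti number of $\tilde T/A$ below $|V|$. That is impossible, because the fundamental group of this graph surjects onto that of $T/A$.

After ribbon moves, the two edges carry the same subgraph $Y$ at $x$. Split off from $x$ a new vertex carrying $Y$, attach the two edges to it, and contract both. This performs the fold and reduces the number of edges.

Repeating these operations makes $f$ injective. It is then an isomorphism, since $T$ is minimal.

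We end with a rose whose vertex group is $A_{R\setminus U}$. This group now has an Artin basis whose vertices and edges represent the same $A$-conjugacy classes as those of $S\setminus V$. Each $u\in U$ centralises its edge group. By Lemma 3.1, moves (M1) turn the loops into identity maps, with stable letters conjugate to the elements of $U$. Applying (M0) gives an Artin basis $S^*$ that agrees with $R$ on large edges and has fewer unmatched vertices.

*Step 5: reduction to the moves.* In every assembly used above, the elements of $S\setminus V$ are elliptic. So $V$ generates the first homology of the underlying graph. Each non-separating edge therefore has a lift on the axis of some $v\in V$, and $D(v)$ fixes that lift. The edge group is also contained in a conjugate of $D$, so it is conjugate to $D$. By (P2) and Lemma 3.1, all non-separating edges carry isomorphic subgraphs.

Contract a maximal tree in each assembly to obtain a rose. Any two maximal trees differ by exchanges of non-separating edges, and these are moves (M3). A ribbon move becomes (M1) or (M2). A contraction or expansion does not change the rose, for suitable maximal trees. This proves the first assertion.

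*Step 6: the additional hypothesis.* By Lemma 3.1 we now have $N(D)=D\,C(D)$.

Consider any of our assemblies, or a contraction of one, with tree $\tilde T$. Two edges of $\mathrm{Fix}(D)$ in the same $A$-orbit are in the same $N(D)$-orbit, since both have stabiliser $D$. So the map of connected graphs
$$\mathrm{Fix}(D)/N(D)\to\tilde T/A$$
is injective on edges. It is surjective on first homology, because each $v\in V$ has a conjugate in $N(D)$. Identifying two vertices would create a new cycle, so the map is also injective on vertices. Consequently, at each vertex, the incident edge groups that are $A$-conjugate to $D$ are conjugate in the vertex group.

Consider the two edges involved in one of our moves (M3). By the last observation, ribbon moves make them carry the same subgraph at each end. Their isomorphisms then differ by a permutation induced by $N(D)$, hence by $D$. This permutation is a ribbon, so one more ribbon move makes the two edges identical. Thus this move (M3) is a composition of moves (M1) and (M2).

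To each rose in the sequence associate a labelled graph, by replacing each loop with a right-angled vertex joined to the subgraph at one of its ends. All these subgraphs differ by ribbons. Moving a right-angled vertex along a ribbon is a move (M2). So the graphs of $S$ and $S^*$ are related by moves (M2) between graphs without loops.

In the Coxeter group, such a move conjugates one side of an amalgam by an element of the other. The new generating set is angle-compatible with the old one. By (P4), the graphs are twist equivalent. ∎

## 8. Proof of Theorem B

The moves preserve the Artin group. We saw in §3 that they preserve the numbers of vertices and labelled edges, and that equivalence under them is decidable.

Conversely, let $R$ and $S$ be Artin bases of one group, with graphs Γ and Λ. By Proposition 5.1, Λ is locally reducible. By Propositions 5.3 and 6.1, we may assume that $S$ and $R$ agree on large edges, without changing either graph. Apply Proposition 7.1 until all vertices are matched. This changes Λ by (M0)–(M3) and leaves Γ unchanged.

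The squares of the elements of the two bases now have the same normal closure. So $S$ and $R$ project to Coxeter generating sets of one group. We check that these are angle-compatible.

For single vertices and large edges this has been arranged. Let $s,t\in S$ be joined by an edge labelled 2. Up to inversion they are distinct commuting $R$-reflections, so they fix a common point of the Deligne complex of $R$. By (D2) they lie in different factors of that point. Hence they are simultaneously conjugate to elements of $R$, up to inversion.

By (P4), the two graphs are now twist equivalent. This proves (1).

For (2), it suffices to check the additional hypothesis of Proposition 7.1 for Γ.

* If Γ has no right-angled vertex, it is vacuous.
* If Γ is even, all ribbons are identity maps.
* If Γ is two-dimensional, the link of a right-angled vertex has no edges. It therefore has at most one vertex, or is irreducible and not spherical. In both cases its only ribbon to itself is the identity.

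Finally, twists do not change an even graph, so (3) follows from (2). ∎
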